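\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Blow-up via Evaporative Cooling]
{Finite Time Blow-up for a Boltzmann Equation via Evaporative Cooling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the unforced Boltzmann equation in $\R^3$, with constant collision
kernel or any bounded Maxwellian kernel, has non-negative solutions of finite mass,
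energy and entropy which blow up in finite time. The data can be taken smooth and
bounded, or else compactly supported. In both cases they lie in weighted $L^p$ for
any prescribed $p<\infty$, and in $L^2_vH^\alpha_x$ with any prescribed weight and
any prescribed $\alpha<1$. The solution is unique, also among DiPerna--Lions
solutions. Its supremum and its scaling-critical $L^3$ norm both diverge. The
mechanism is evaporative cooling of a collapsing core. Particles are removed from
the core according to their velocity by thin beams, which are part of the data and
are arranged as Venetian blinds. The case of Schwartz data is not settled.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the breakdown of large solutions of Boltzmann's equation
\begin{equation}\label{eq:B}
(\partial_t+v\cdot\nabla_x)f=Q(f,f),\qquad x,v\in\R^3 .
\end{equation}
The collision operator is $Q(f,g)=Q^+(f,g)-f\rho_g$, where $\rho_g=\int g\,dv$ and
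\[
Q^+(f,g)(v)=\int_{\R^3}\int_{\mathbb S^2}
\mathbf b\Big(\omega\cdot\frac{v-v_*}{|v-v_*|}\Big)f(v')g(v_*')\,d\omega\,dv_* ,
\]
\[
v'=v+(\omega\cdot(v_*-v))\omega,\qquad v_*'=v_*-(\omega\cdot(v_*-v))\omega .
\]
The kernel $\mathbf b\ge0$ is any bounded even function, normalized to have
integral one over the sphere. This is the case of Maxwell molecules with cut-off,
and it includes the constant kernel.

Chen, Denlinger and Pavlovi\'c \cite{CDP1,CDP2} used the Wigner transform to
construct local solutions of \eqref{eq:B} in Sobolev spaces, and showed that
regularity persists as long as a low norm stays finite. Dispersive methods have
since produced global solutions for data which are small in a critical norm
\cite{CSZ,HJKL}. It is natural to ask whether the smallness can be removed, that
is, whether collisions can concentrate a gas at all. The renormalized solutions of
DiPerna and Lions \cite{DL} do not decide this, since they are only controlled in
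$L\log L$. (For hard spheres and rough data they have been shown in the preprint
\cite{OA} to be non-unique.)

Singularities have recently been constructed for kernels which grow like
$|v-v_*|^\gamma$ with $\gamma>\sqrt3$: see \cite{BCGJVY} for the Landau equation,
\cite{JSWZZ} for Boltzmann's equation with cut-off, and \cite{NC} without cut-off.
These solutions have smooth data and follow an imploding solution of the Euler
equations; in \cite{BCGJVY,JSWZZ} the function $f$ itself stays bounded. Golding,
Henderson and Silvestre \cite{GHS} showed that the known smooth implosions cannot
be lifted in this way when $\gamma<\sqrt3$, a range which contains all inverse
power laws and hard spheres. Blow-up is also known when the loss term is deleted
\cite{ACI}, and for homoenergetic solutions, which have infinite mass
\cite{Ni,CGN}.

We show that \eqref{eq:B} itself has solutions of finite mass and energy whose
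$L^p_{x,v}$ norms become infinite in finite time, starting from subcritical data.
Free transport preserves these norms and the loss term decreases them. The
singularity is therefore created by the gain term.

The construction has three ingredients. The first is evaporative cooling, familiar
from atomic physics \cite{KvD}. If the fastest particles of a gas are removed and
the rest is allowed to thermalize, then the temperature falls much faster than the
density, and the phase space density grows. We apply this to a core which is
falling freely towards the origin. Compression raises the collision rate, while
cooling prevents the pressure from halting the collapse.

The second ingredient removes particles without any force. A fast beam knocks
particles out of the core at a rate equal to its own density, and it can do so
while having a very small norm. This feature of the loss term was used by Chen and
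Holmer \cite{CH} to prove ill-posedness. The rate does not depend on the velocity
of the target, so a beam seems unable to select fast particles. The third
ingredient overcomes this. We shape the beam in the $(t,x_i)$ plane as an iterated
Venetian blind, in the manner of Besicovitch and Falconer \cite{Fa}. Such a set
meets every line whose slope is in a given interval, and very few lines of other
slopes.

The beams are needed at every scale, and this limits the regularity of the data.
We come arbitrarily close to $L^2_vH^1_x$, or to the bound
$f_0\lesssim\jb v^{-3}$, but we do not reach either. In particular the data are
less regular than those of \cite{JSWZZ}, and we do not obtain blow-up from
Schwartz data. The proof also does not cover hard spheres, for which the core
would be opaque to the particles knocked out of it.

\textbf{Organization of the paper.} Section \ref{sec:main} fixes notation and
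states the theorem. Section \ref{sec:lem} contains two lemmas. In Section
\ref{sec:cycle} we construct an idealized cooling cycle, and in Section
\ref{sec:stab} we prove that it is stable. Section \ref{sec:abs} realizes the cycle
by an absorption rate depending only on time and position. In Section
\ref{sec:beams} this absorption is supplied by beams and the theorem is proved.
Estimates for the gain term and the uniqueness argument are given in Appendices
\ref{app:gain} and \ref{app:uniq}.

\section{Notation and Main Results}\label{sec:main}

\subsection{Notation}

We write $\jb v=(1+|v|^2)^{1/2}$, $P_k=\jb v^{-k}$, and
$\|f\|_{(k)}=\sup\jb v^k|f|$, the supremum being over velocity and position. We set
$Q^s(f,g)=Q^+(f,g)+Q^+(g,f)$. The spaces of \cite{CDP1,CDP2} are given, in terms of
$f$, by the norms
\[
\|f\|_{H^{\alpha,\beta}}=\|\jb v^\beta\jb{\nabla_x}^\alpha f\|_{L^2_{x,v}} .
\]
For a planar set $\Sigma$, we denote by $\Sigma^\zeta$ its closed
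$\zeta$-neighborhood. A \emph{trajectory} is a characteristic of free transport.

By a \emph{solution} of \eqref{eq:B} we mean a function $f\ge0$ with
$\|f(t)\|_{L^1}\le\|f_0\|_{L^1}$ such that, along almost every trajectory, the gain
and loss terms are locally integrable and \eqref{eq:B} holds in integrated form.
The renormalized solutions of \cite{DL} are solutions in this sense.

\subsection{Previous results}

Equation \eqref{eq:B} is locally well-posed in $H^{\alpha,\beta}$ for
$\alpha,\beta>1$ \cite{CDP1,CDP2}, and the threshold $\alpha=1$ is sharp
\cite{CH}. The equation is invariant under
\[
f\mapsto\tau^{-1}V^{-3}f\big(t/\tau,\ x/(\tau V),\ v/V\big),
\]
so the critical spaces are $H^{1/2,1/2}$ and weighted $L^3_{x,v}$. Global existence
for regular data which are small in the former sense is proved in \cite{CSZ}. For
the kernel $|\cos\theta|$, global existence and uniqueness hold if
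$\jb v^\ell f_0$ is small in $L^3$ and belongs to $L^{15/8}$, where $\ell>10/9$
\cite{HJKL}. Weighted $L^p$ spaces with $p>3$, and $H^{\alpha,\beta}$ with
$\alpha,\beta>1/2$, are subcritical.

\subsection{Main results of this paper}

\begin{theorem}\label{thm:main}
Let $p_1\in[2,\infty)$, $\alpha\in(0,1)$, $\beta\ge2$, $r\in[0,3)$ and $\nu_0>0$.
There exist $\nu\ge\nu_0$, $T>0$ and $f_0\ge0$ with
\begin{equation}\label{eq:data}
\jb x^\beta\jb v^\beta f_0\in L^1\cap L^{p_1},\qquad f_0\in H^{\alpha,\beta},
\end{equation}
which may be required to satisfy either one of the conditions
\begin{itemize}
\item[(A)] $f_0$ has compact support in $\R^3\times\R^3$;
\item[(B)] $f_0\in C^\infty(\R^3\times\R^3)$ and $\jb v^rf_0$ is bounded,
\end{itemize}
such that the following hold.

(i) Equation \eqref{eq:B} has exactly one solution $f$ on $[0,T)$ with datum $f_0$.
For every $T'<T$, $f\in L^\infty([0,T'];L^1\cap L^{p_1})$ and $\rho_f$ is bounded
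on $[0,T']$. In case (B), $f$ is bounded on $[0,T']$.

(ii) For $0\le t<T$, $1\le p\le\infty$ and $0\le\alpha'<3/2$,
\begin{equation}\label{eq:blow}
\|f(t)\|_{L^p_{x,v}}\gtrsim(T-t)^{-1-3\nu+\frac{3+6\nu}p},\qquad
\|f(t)\|_{H^{\alpha',0}}\gtrsim(T-t)^{\frac12-\alpha'(1+\nu)} .
\end{equation}
\end{theorem}

\begin{remark}
The first exponent in \eqref{eq:blow} is negative when $p>2+(1+3\nu)^{-1}$. Thus
the $L^3$ and $L^\infty$ norms blow up, and so does any prescribed $L^p$ norm with
$p>2$ if $\nu_0$ is large. The data have finite mass, energy and entropy, so every
DiPerna--Lions solution starting from $f_0$ becomes singular at time $T$. In
particular, the small data theorem of \cite{HJKL} has no analogue for large data.
\end{remark}

\begin{remark}\label{rem:stable}
The blow-up is stable. The datum has the form $f_0=B^0(0)+G_0$, where $B^0$
consists of the beams and $G_0\in C_c^\infty$. Conclusions (i) and (ii) remain
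true, with the same $T$, if $G_0$ is replaced by any non-negative integrable
function which is close enough to it in the norm $\|\cdot\|_{(4)}$.
\end{remark}

\section{Two Lemmas}\label{sec:lem}

The first lemma is proved in Appendix \ref{app:gain}. Its norms are taken in $v$
only.

\begin{lemma}\label{lem:gain}
Let $k>3$.

(a) $\|Q^+(f,g)\|_\infty\lesssim
\|f\|_\infty^{2/3}\|f\|_1^{1/3}\|g\|_\infty^{1/3}\|g\|_1^{2/3}$.

(b) $Q^+(P_k,P_k)\lesssim P_k$.

(c) If $0\le h\le1$ is supported in $|v|\le L$, then
$Q^s(h,P_k)\lesssim_L\|h\|_1^{1/3}P_k$.

(d) If $h\ge0$, then $Q^s(h,P_k)(v)\lesssim\int(1+|v-w|^{-2})h(w)\,dw$.

(e) Let $3<q\le4$, $0<V\le1$, and $\Pi_V(v)=\min(1,V+|v|)\,(V+|v|)^{-q}$. Let
$E=\{|v|\le W,\ |v\wedge e|\le\varphi W\}$, where $W\ge1$, $\varphi\le1$, $|e|=1$.
Let $E'$ be another such set, with parameters $W',\varphi'$. Then
\[
Q^s\big(\one_E,V^{-3}P_q(\cdot/V)\big)\lesssim W^4\varphi^{1/2}\,\Pi_V,\qquad
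Q^s(\one_E,\one_{E'})\lesssim(WW')^4(\varphi\varphi')^{1/4}\,\Pi_V .
\]
\end{lemma}

Since $|v|^2\le|v'|^2+|v_*'|^2$, part (b) implies the tame estimate
\begin{equation}\label{eq:tame}
\|(c+\jb v)^jQ^+(f,f)\|_{(4)}\lesssim_j\|(c+\jb v)^jf\|_{(4)}\,\|f\|_{(4)},
\end{equation}
uniformly in $c\ge0$.

The second lemma is a finite version of the Venetian blind construction \cite{Fa}.
We include the short proof.

\begin{lemma}\label{lem:blind}
Let $[k_1,k_2]$ be a non-degenerate interval and $J\subset\R$ a compact set
disjoint from it. Let $s'<s''$ and $Y,\eta>0$. There are a compact set
$\Sigma\subset(s',s'')\times\R$ and $\zeta>0$ such that:

(i) every line $y=c+ks$ with $k\in[k_1,k_2]$ and $|c|\le Y$ meets $\Sigma$;

(ii) for each $k\in J$, the set of $c$ for which this line meets $\Sigma^\zeta$ has
measure at most $\eta$.
\end{lemma}

\begin{proof}
Use the coordinates $X_i=y-k_is$, $i=1,2$. Then $y-ks=(1-p)X_1+pX_2$, where
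$p\in[0,1]$ for $k\in[k_1,k_2]$. For $k\in J$ we have $y-ks=p(X_2-tX_1)$, where $p$
is bounded and $t=(p-1)/p$ lies in a compact interval
$[t_0,t_*]\subset(0,\infty)$. Say that a segment has gradient $t$ if $X_2-tX_1$ is
constant on it. Suppose we increase the gradient $t>0$ of a segment, keeping its
center and its $X_1$-range. Then its image under $(1-p)X_1+pX_2$ can only grow, for
every $p\in[0,1]$.

The lines in (i) are transversal to segments of gradient $t_0$. By compactness,
some finite union $E_0$ of such segments in the strip meets all of them. Let $L$ be
the sum of their $X_1$-lengths, and let $t_j=t_0+j\eta'$. Given $E_j$, cut its
segments into short pieces and raise their gradient from $t_j$ to $t_{j+1}$ as
above. The resulting set $E_{j+1}$ satisfies (i), has the same $L$, and lies in as
small a neighborhood of $E_j$ as we please.

For $t\in[t_j,t_{j+1}]$, the image of $E_j$ under $X_2-tX_1$ is a finite union of
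intervals of total length at most $\eta'L$. Hence $E_j$ has a neighborhood $U_j$ in
the strip whose image has measure at most $2\eta'L$ for all such $t$. Choose
successively $E_{j+1}\subset U_{j+1}\subset U_j$, and stop when $t_j>t_*$. The last
set satisfies (ii) if $\eta'$ is small.
\end{proof}

\section{A Cooling Cycle}\label{sec:cycle}

We work in variables which follow a free collapse, as in Nikolskii's transformation
\cite{Ni}. If $f$ solves \eqref{eq:B} for $t<1$, set
\begin{equation}\label{eq:conf}
s=\frac1{1-t},\qquad y=sx,\qquad w=x+\frac vs,\qquad f=NF .
\end{equation}
Here $N>0$ is a constant. We have
$\partial_t+v\cdot\nabla_x=s^2(\partial_s+w\cdot\nabla_y)$, and $dv=s^3dw$ at fixed
$x$. Therefore
\begin{equation}\label{eq:F}
(\partial_s+w\cdot\nabla_y)F=Ns\,Q(F,F).
\end{equation}
For $\sigma,\mu>1$, define
\[
(\cR F)(y,w)=\sigma^2\mu^{-3}F(\sigma y/\mu,\ w/\mu).
\]
If $F(s)$ solves \eqref{eq:F}, then so does $\cR F(\sigma s)$. We define $\nu$ by
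$\mu=\sigma^{1+\nu}$.

Let $\cC=\{w\in[-R,R]^3:|w_1|\ge\vartheta\}$ be a cube with a thin slab removed,
and let $s_*\in(1,\sigma)$. The \emph{cycle} $\cF$ acts on functions supported in
$\R^3\times\cC$ as follows. Solve \eqref{eq:F} on $[1,s_*]$ and multiply by
$\one_\cC(w)$. Then continue up to $s=\sigma$, apply $\cR$, and multiply by
$\one_\cC(w)$ again. Removing the tails cools the gas. Removing the slab twice
causes a loss which increases with the density, and this will make the cycle
stable.

\begin{proposition}\label{prop:cycle}
The parameters can be chosen, with $\nu$ as large as we wish, so that $\cF$ has a
fixed point $g=g(w)\ge0$, $g\ne0$, with the following properties. The corresponding
solution $g(s,w)$ is bounded in $\|\cdot\|_{(5)}$ during the cycle. The derivative
$\cA_0$ of $\cF$ at $g$, acting on functions of $w$ only, has spectral radius less
than one on $L^2(\cC)$.
\end{proposition}

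\begin{proof}
\emph{Step 1: thermalization.} Let $M$ be the standard Maxwellian and
$\cH=L^2(M^{-1}dw)$. By Jensen's inequality, $Q$ is a bounded bilinear map on
$\cH$. Its linearization at $M$ is self-adjoint and non-positive. The null space is
spanned by $M,wM,|w|^2M$, and there is a spectral gap \cite{WCU,Bo}.

Let $\Phi_t$ be the flow of $\partial_tf=Q(f,f)$, and let $\cM f$ be the Maxwellian
with the same mass, momentum and energy as $f$. Take $f$ in a small complex ball
about $M$. Then $\Phi_tf-\cM f$ is orthogonal to the null space, and solves the
linearized equation up to terms with small coefficients. It therefore decays
exponentially, uniformly on the ball. By Cauchy's estimates, $\Phi_t\to\cM$ in
$C^1$ on a smaller ball.

\emph{Step 2: the cycle on Maxwellians.} Let $\fa=\int_{|w_1|>R}M$, and define
$\vartheta$ by $\int_{|w_1|<\vartheta}M=6\fa$. In this step $o(1)$ and $\sim$ refer
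to $R\to\infty$. Consider the map
\[
\mathcal G_\varepsilon f=\cM\big(\one_\cC\Phi_\varepsilon(\one_\cC f)\big)
\]
on Maxwellians near $M$, in the coordinates $(\log\rho,\log\theta,u)$ given by
density, temperature and mean velocity. By reflection symmetry, its derivative at
$M$ splits into a block for $u$ and a block for $(\log\rho,\log\theta)$.

First let $\varepsilon=0$. The $u$ block is diagonal, with entries
\begin{equation}\label{eq:ublock}
\int_\cC w_i^2M\Big/\int_\cC M=1-\fa R^2(1+o(1)).
\end{equation}
Let $M_\theta$ be the centered Maxwellian of mass one and temperature $\theta$, and
put
\[
\mathsf n=\int_{\cC^c}M_\theta,\qquad
\mathsf e=\int_{\cC^c}\big(|w|^2/\theta-3\big)M_\theta .
\]
For $u=0$ the map is $\rho'=\rho(1-\mathsf n)$,
$\theta'=\theta\big(1-\frac{\mathsf e}{3(1-\mathsf n)}\big)$. At $\theta=1$,
\[
\mathsf n\sim9\fa,\qquad \mathsf e\sim3\fa R^2,\qquad
\partial_\theta\mathsf n=\mathsf e/2,\qquad
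\partial_\theta\mathsf e\sim\tfrac32\fa R^4 .
\]
The second block is therefore
\[
\begin{pmatrix}1&-\frac32\fa R^2(1+o(1))\\ 0&1-\frac12\fa R^4(1+o(1))\end{pmatrix}.
\]

Now fix $R$ and let $\varepsilon$ be small. The matrix changes by
$O(\varepsilon)$. Put $g_1=\one_\cC M$. Since $Q$ conserves mass and energy and is
quadratic, the first column changes by
$-\varepsilon(1-\mathsf n)^{-1}(\mathsf n_1,\mathsf e_1/3)+O(\varepsilon^2)$, where
\[
\mathsf n_1=\int_{\cC^c}Q^+(g_1,g_1),\qquad
\mathsf e_1=\int_{\cC^c}\big(|w|^2/\theta'-3\big)Q^+(g_1,g_1).
\]
Consequently the eigenvalue $1$ moves to
\[
1-\frac{\varepsilon}{1-\mathsf n}
\Big(\mathsf n_1-(1+o(1))\frac{\mathsf e_1}{R^2}\Big)+O(\varepsilon^2).
\]
We have $Q^+(g_1,g_1)\le Q^+(M,M)=M$, so $\mathsf e_1\le(3+o(1))\fa R^2$. By Lemma
\ref{lem:gain}(a), $Q^+(g_1,g_1)\to M$ uniformly. Integrating over the slab gives
$\mathsf n_1\ge(6-o(1))\fa$. Thus, for $R$ large and then $\varepsilon$ small, both
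eigenvalues of this block lie in $(0,1)$.

Let $\rho_1,\theta_1$ be the density and temperature of $\mathcal G_\varepsilon M$,
and \emph{define} $\sigma=\rho_1^{-1/2}$ and $\mu=\theta_1^{-1/2}$. Then
$\cR\mathcal G_\varepsilon M=M$. Moreover $1-\rho_1\sim9\fa$ and
$1-\theta_1\sim\fa R^2$, so $\nu\sim R^2/9$. The map $\cR$ leaves the second block
unchanged and multiplies \eqref{eq:ublock} by $\mu=1+\frac12\fa R^2(1+o(1))$. Hence
the derivative of $\cR\mathcal G_\varepsilon$ at $M$ has spectral radius less than
one.

\emph{Step 3: the fixed point.} Define $s_*$ by $N(s_*^2-1)/2=\varepsilon$. On
functions of $w$,
\[
\cF f=\one_\cC\cR\,\Phi_{N(\sigma^2-1)/2-\varepsilon}(\one_\cC\Phi_\varepsilon f).
\]
By Step 1, as $N\to\infty$ this converges to
$\one_\cC\cR\cM(\one_\cC\Phi_\varepsilon f)$, in $C^1$ near $\one_\cC M$ in
$L^2(\cC)$. The limit map fixes $\one_\cC M$. Its derivative there has the same
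non-zero spectrum as that of $\cR\mathcal G_\varepsilon$ at $M$. So in an
equivalent norm it is a contraction of a small ball, and so is $\cF$ for large $N$.
We obtain the fixed point $g=\lim_j\cF^j(\one_\cC M)\ge0$ and the spectral bound.

\emph{Step 4: boundedness.} Along the orbit $\cF^j(\one_\cC M)$, the solution $f$
of $\partial_tf=Q(f,f)$ is bounded in $\cH$ and has mass at least $1/2$. Thus
$h=\jb w^5f$ is bounded in $L^1\cap L^2$, and $\jb w^5Q^+(f,f)\le Q^+(h,h)$. Split
the first argument at the height $\|h\|_\infty^{1/2}$. The upper part has $L^1$
norm $O(\|h\|_\infty^{-1/2})$, so Lemma \ref{lem:gain}(a) gives
\[
\|Q^+(h,h)\|_\infty\le C(1+\|h\|_\infty)^{5/6}\le C'+\tfrac14\|h\|_\infty .
\]
Hence $\|\Phi_tf\|_{(5)}\le e^{-t/4}\|f\|_{(5)}+4C'$. The map $\one_\cC\cR$ at most
doubles this norm. For large $N$ the orbit is therefore bounded in
$\|\cdot\|_{(5)}$, and so are $g$ and $g(s)$.
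\end{proof}

\section{Stability of the Cycle}\label{sec:stab}

We now allow perturbations which depend on $y$. Without rescaling, $m$ cycles amount
to solving \eqref{eq:F} on $[1,\sigma^m]$, multiplying by $\one_{\cC_j}(w)$ at
certain \emph{cut times} $s_1<\dots<s_{2m}=\sigma^m$. Each $\cC_j$ is one of the
sets $\mu^{-n}\cC$, and the set used at time $\sigma^n$ is $\mu^{-n}\cC$. Choose
$m_0$ with $\mu^{m_0}\vartheta>R$. Then
\begin{equation}\label{eq:disj}
\mu^{-n}\cC\cap\mu^{-n-m_0}\cC=\emptyset .
\end{equation}
In words, no particle survives more than $m_0$ cycles without colliding.

\begin{proposition}\label{prop:lin}
Let $\cA$ be the derivative of $\cF$ at $g$, acting on $L^\infty(\R^3\times\cC)$.
Then $\|\cA^m\|\to0$ as $m\to\infty$.
\end{proposition}

\begin{proof}
Between cut times, the linearized equation is
\[
(\partial_s+w\cdot\nabla_y+Ns\rho_{g(s)})h=Ns\,\mathsf K_sh,\qquad
\mathsf K_sh=Q^s(g(s),h)-g(s)\rho_h .
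\]
By Lemma \ref{lem:gain}, $\mathsf K_s$ is bounded for both $\|\cdot\|_{(4)}$ and
$\|\cdot\|_{(5)}$, and its kernel is $O(1+|w-w'|^{-2})$.

\emph{Step 1: smoothing.} Let $m_1=3(m_0+1)$. We claim that
\begin{equation}\label{eq:split}
\cA^{m_1}=T_1+T_2,\qquad \cA_0^{m_1}=T_1'+T_2',
\end{equation}
where $T_1,T_1'$ have norm at most $1/2$ on $L^\infty$, the operator $T_2$ maps
$L^\infty$ boundedly into every $W^{k,\infty}_yL^\infty_w$, and $T_2'$ maps
$L^2(\cC)$ boundedly into $L^\infty(\cC)$. The argument is the usual iteration of
Duhamel's formula \cite{Vi}.

The Duhamel series converges in operator norm, so it suffices to approximate each
term. By \eqref{eq:disj}, only terms with $j\ge3$ factors $\mathsf K$ are non-zero.
We may restrict each intermediate velocity to a large ball at a small cost in norm,
by using $\|\cdot\|_{(5)}$ before the restriction and $\|\cdot\|_{(4)}$ after it.
We may then delete a small neighborhood of $w=w'$ from each kernel. Up to the final
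rescaling, what remains is
\[
h\mapsto\int k(\mathbf s,w,w_{j-1})\,p(\mathbf s,w_0,\dots,w_{j-1})\,
h\Big(y-t_jw-\sum_{i<j}t_iw_i,\ w_0\Big)\,d\mathbf s\,dw_0\cdots dw_{j-1}.
\]
Here $k,p$ are bounded and compactly supported, $\mathbf s$ denotes the collision
times, and $t_0,\dots,t_j$ are the lengths of the free flights. On functions of $w$
alone this operator maps $L^2$ to $L^\infty$, which proves the second claim.

Next approximate $p$ in $L^1$ by a $C_c^\infty$ function supported in $t_1>0$. The
error in operator norm is small because $k$ is bounded. Since $j\ge3$, $k$ does not
depend on $w_1$. Thus any number of $y$-derivatives can be moved onto $p$ by
integrating by parts in $w_1$. This proves \eqref{eq:split}.

\emph{Step 2: functions of $w$.} We have
\[
\cA_0^{nm_1}=(T_1')^n+\sum_{i<n}(T_1')^i\,T_2'\,\cA_0^{(n-1-i)m_1}.
\]
By Proposition \ref{prop:cycle}, $\cA_0$ therefore has spectral radius less than
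some $c<1$ on $L^\infty(\cC)$ as well. Let $\cA_0$ act on $h(y,w)$ with $y$ as a
parameter, and introduce the equivalent norm
$|h|_*=\sum_{i\ge0}c^{-i}\|\cA_0^ih\|_\infty$. Then $|\cA_0h|_*\le c|h|_*$.

\emph{Step 3: smooth functions of $y$.} Let $\lambda=\mu/\sigma>1$. Let $h^0(s)$
solve the linearized equation without the transport term. The difference $h-h^0$
solves the full linearized equation with source $-w\cdot\nabla_yh^0$, and
$\|w\cdot\nabla_yh^0\|_{(4)}\lesssim\|\nabla_yh(1)\|_\infty$. It follows that
$|\cA h|_*\le c|h|_*+C|\nabla_yh|_*$. Since $\nabla_y\cA=\lambda^{-1}\cA\nabla_y$,
\[
|\nabla_y^i\cA h|_*\le\lambda^{-i}\big(c|\nabla_y^ih|_*+C|\nabla_y^{i+1}h|_*\big)
\quad(i<k),\qquad
|\nabla_y^k\cA h|_*\le C\lambda^{-k}|\nabla_y^kh|_* .
\]
Take $k$ with $C\lambda^{-k}<1$. This triangular system shows that $\cA^n\to0$
exponentially on $W^{k,\infty}_yL^\infty_w$. The proposition now follows from
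$\cA^{nm_1}=T_1^n+\sum_{i<n}\cA^{(n-1-i)m_1}T_2T_1^i$.
\end{proof}

Fix $m>m_0$ such that $\|\cA^m\|\le1/4$ and $S:=\sigma^m\ge9$. We call a block of
$m$ cycles a \emph{stage}. By Lemma \ref{lem:gain}(b), the solution of \eqref{eq:F}
with cuts depends smoothly on its datum, near $g$, in the norm $\|\cdot\|_{(5)}$.
We may therefore fix $\delta\in(0,1)$, with $\delta|\cC|\le\frac14\int g$, having
the following property. If $I_0\ge0$ is supported in $\R^3\times\cC$ and
$\|I_0-g\|_\infty\le\delta$, then the solution $I$ with cuts exists on $[1,S]$ and
\begin{equation}\label{eq:ideal}
0\le I\le C\jb w^{-5},\qquad \|\cR^mI(S)-g\|_\infty\le\delta/3 .
\end{equation}
Note that $\cR$ does not increase the supremum norm.

\section{Cooling by Absorption}\label{sec:abs}

In this section we replace the cuts by an absorption rate $a(s,y)$ which does not
depend on the velocity. We also localize the gas in space. Write $z=(y,w)$.

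A set $Z\subset\R^3\times[-R,R]^3$ is \emph{$\eta$-thin} if it is contained in
\[
\{w\in\mathcal N\}\cup\bigcup_{i=1}^3\{y_i\in Z_i(w_i)\},
\]
where $\mathcal N\subset\R^3$ and all the sets $Z_i(w_i)\subset\R$ have measure at
most $\eta$. Free transport preserves this property, so we may regard $Z$ as a set
of trajectories. Let $Z_{s,y}$ be the set of velocities of those trajectories of
$Z$ which pass through $y$ at time $s$. Along any trajectory $y(s)$ with velocity
$w$, Fubini's theorem gives
\begin{equation}\label{eq:thin}
\int_1^S|Z_{s,y(s)}|\,ds\le S\eta+\sum_i\int_{[-R,R]^3}
\min\Big(S,\frac\eta{|w_i-w_i'|}\Big)dw'\lesssim\eta^{1/2}.
\end{equation}

Given $D$ and $\eta$, let $\Omega=[-D,D]^3\times\cC$. Let
$\Omega_S=S^{-\nu}[-D,D]^3\times\mu^{-m}\cC$ be the set which $\cR^m$ carries onto
$\Omega$. A function $u_0$ supported in $\Omega$ is \emph{admissible} if
$0\le u_0\le\|g\|_\infty+1$, and $|u_0-g|\le\delta$ on $\Omega$ outside an
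$\eta$-thin set.

\begin{proposition}\label{prop:abs}
There are constants $D,\eta,a_0,K,Y_0>0$ with the following property. For every
$Y\ge Y_0$ and every sufficiently small $\Delta>0$, there are $\zeta,H>0$ and
compact sets $\Sigma_1,\Sigma_2,\Sigma_3$, with
$\Sigma_i^{3\zeta}\subset(1,S)\times\R$, such that the following holds. Let
$a(s,y)\ge0$ be bounded, and suppose that for $|y|\le Y':=2SY$,
\begin{equation}\label{eq:a}
\begin{aligned}
a&\ge H&&\text{if }(s,y_i)\in\Sigma_i^\zeta\text{ for some }i,\\
a&\le a_0&&\text{if }(s,y_i)\notin\Sigma_i^{3\zeta}\text{ for all }i .
\end{aligned}
\end{equation}
Let $u$ solve $(\partial_s+w\cdot\nabla_y+a)u=Ns\,Q(u,u)$ with an admissible datum
$u_0$ at $s=1$. Then:

(i) $u$ exists on $[1,S]$, and $0\le u\le K\jb z^{-10}$.

(ii) On $\Omega$ we have $\cR^mu(S)\le g+\delta/2$. Outside an $\eta$-thin subset
of $\Omega$ we also have $\cR^mu(S)\ge g-\delta/2$.

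(iii) Along every trajectory with $|z(S)|\le Y$ and $z(S)\notin\Omega_S$, we have
$\int_{S-2\Delta}^Sa\,ds\ge1/\Delta$.
\end{proposition}

\begin{proof}
Let $Z$ be the exceptional set of $u_0$. Define $I_0=u_0$ on $\Omega\setminus Z$
and $I_0=g$ elsewhere, and let $I$ be as in \eqref{eq:ideal}. Fix $A$,
independently of $u_0$ and $D$, such that
\[
A\ge1+\sup_s\|I(s)\|_{(4)}+(\|g\|_\infty+1)\sup_\cC\jb w^4 .
\]
Constants $C$ below do not depend on the parameters chosen in this proof. The symbol
$o(1)$ refers to $\Delta\to0$ with $\ell,\eta,a_0,Y$ fixed.

\emph{Step 1: the absorbing sets.} Let $\ell\ge2R$ be large. Put
$D(s)=D-\ell(s-1)$, where $D$ is determined by $D(S)=S^{-\nu}D$. The \emph{cone} is
the set $|y|_\infty\le D(s)$, and $w$ is \emph{slow} if $|w|_\infty\le\ell/2$.
Along a slow trajectory, $D(s)-|y|_\infty$ decreases at a rate at least $\ell/2$.
We take $Y_0$ so large that $|z|\le Y_0$ for slow points of the cone. A trajectory
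with $|z|\le Y$ at some time in $[1,S]$ stays in $|y|\le Y'$ for $0\le s\le S$.

Let $\Delta'=2\Delta(Y+\ell)$. The first part of $\Sigma_i$ is the \emph{blanket}
\[
\{1+\Delta\le s\le S-\Delta,\quad D(s)-\Delta'\le|y_i|\le Y'\}.
\]
The second part consists of blinds. Write $\cC_j=J_{j,1}\times J_{j,2}\times
J_{j,3}$. The closure of $[-Y,Y]\setminus J_{j,i}$ is a union of at most three
intervals. Apply Lemma \ref{lem:blind} to each of them, in the \emph{window}
$(s_j-\Delta,s_j)$, with $Y'$ in place of $Y$. For $J$ we take $J_{j,i}$ with small
neighborhoods of its endpoints removed. Add the resulting sets to $\Sigma_i$.

Let $Z_*$ be the set of trajectories which, for some $j$, have $w\in\cC_j$ and meet
the $3\zeta$-neighborhood of a blind in the $j$th window. By Lemma
\ref{lem:blind}(ii) we can arrange that $Z_*$ is $\frac12\mu^{-3m}\eta$-thin. We
take $\zeta$ so small that these neighborhoods stay inside their windows. We also
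require that the $3\zeta$-neighborhoods of the blankets meet the cone only in the
\emph{layer} $|y|_\infty\ge D(s)-2\Delta'$. Finally we take $H$ large. Then
trajectories with $|z(s)|\le Y$ have the following properties:
\begin{equation}\label{eq:kill}
\int_{s-2\Delta}^sa\ge\frac1\Delta\quad\text{if}\quad
\begin{cases}
s=s_j\text{ and }w\notin\cC_j,\text{ or}\\
s\ge1+3\Delta\text{ and }|y(s)|_\infty\ge D(s).
\end{cases}
\end{equation}
Indeed, in the first case the trajectory meets a blind, so it spends a time at
least $\zeta/(1+Y)$ where $a\ge H$. In the second case it lies in a blanket during
$[s-2\Delta,s-\Delta]$. This proves (iii).

\emph{Step 2: outside the cone.} Local existence follows from Lemma
\ref{lem:gain}(b). We assume $\|u\|_{(4)}\le2A$ on an initial time interval and
improve this to $\|u\|_{(4)}\le A$. Dropping the absorption and loss terms,
\eqref{eq:tame} and Gronwall's inequality give
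\begin{equation}\label{eq:tails}
u\le C\jb w^{-5},\qquad u\le K\jb z^{-10}.
\end{equation}
Here $K$ depends on $D$, but not on $Y$, $\Delta$ or $a$. We increase $Y_0$ so that
$\jb w^4u\le1$ for $|z|\ge Y_0$. For $s\le1+3\Delta$ we have
$\|u\|_{(4)}\le\|u_0\|_{(4)}+C\Delta$. In both cases of \eqref{eq:kill}, Duhamel's
formula gives
\begin{equation}\label{eq:small}
\jb w^4u\le2Ae^{-1/\Delta}+C\Delta=o(1).
\end{equation}
Finally, $\jb w^4(u+I)\le C/\ell$ if $w$ is not slow. It remains to treat slow
points of the cone.

\emph{Step 3: inside the cone.} The past trajectory of such a point $(s,y,w)$ lies
in the cone. Let $s^\flat$ be the last cut time $s_j\le s$ with $w\notin\cC_j$, and
let $s^\flat=1$ if there is none. On $(s^\flat,s]$, the difference $d=u-I$
satisfies along the trajectory
\begin{equation}\label{eq:d}
\dot d+(a+Ns\rho_u)d=\Gamma-aI,\qquad
\Gamma=Ns\big(Q^+(u,u)-Q^+(I,I)-I\rho_{d}\big).
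\end{equation}
If $s^\flat>1$, then $\jb w^4|d(s^\flat)|=o(1)$ by \eqref{eq:small}. If
$s^\flat=1$, then $d(1)=0$ unless the trajectory belongs to $Z$.

Call the point \emph{good} if all of the following hold: $s$ is in no window;
$(s,y)$ is not in the layer; the trajectory is not in $Z_*$; and either $s^\flat>1$
or the trajectory is not in $Z$. For a good point, $a\le a_0$ along the trajectory
on $(s^\flat,s]$. Let $\mathcal E(s)$ be the supremum of $\jb w^4|d|$ over good
points up to time $s$. At any $(s,y)$ in the cone, outside the windows and the
layer,
\[
|d|\le(\mathcal E+C/\ell)\jb w^{-4}+C\one_{(Z\cup Z_*)_{s,y}}(w).
\]
Lemma \ref{lem:gain}(b),(c) then give
\[
\jb w^4|\Gamma|\le C\big(\mathcal E+\ell^{-1}+|(Z\cup Z_*)_{s,y}|^{1/3}\big).
\]
Elsewhere $\jb w^4|\Gamma|\le C$. A slow trajectory spends a time $o(1)$ in the
windows and the layer. By \eqref{eq:thin} and H\"older's inequality, \emph{every}
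slow trajectory in the cone therefore satisfies
\[
\int_1^s\jb w^4|\Gamma|\le C\int_1^s\mathcal E+C(\ell^{-1}+\eta^{1/6})+o(1).
\]
Using \eqref{eq:d} at good points, followed by Gronwall's inequality, we obtain
\[
\mathcal E+\int_1^s\jb w^4|\Gamma|\le C(\ell^{-1}+\eta^{1/6}+a_0)+o(1).
\]
We fix $\ell,\eta,a_0$ so that the first term on the right is at most $\delta/12$.
This choice does not involve $Y$.

Since $aI\ge0$, \eqref{eq:d} also gives an upper bound at all slow points of the
cone, good or not:
\begin{equation}\label{eq:upper}
\jb w^4u\le\jb w^4I+\delta/6+\one_{\{s^\flat=1\}}\jb w^4u_0 ,
\end{equation}
with $u_0$ evaluated at the start of the trajectory. The right side is at most $A$.
This closes the bootstrap, and (i) follows from \eqref{eq:tails}.

\emph{Step 4: the final time.} The set $\Omega_S$ consists of slow points of the
cone at time $S$. By \eqref{eq:disj}, all of them have $s^\flat>1$. Hence
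\eqref{eq:upper} gives $u\le I+\delta/6$ on $\Omega_S$. Moreover
$|u-I|\le\delta/6$ outside $Z_*$ and the layer. After rescaling, these two sets form
an $\eta$-thin set if $\Delta$ is small. Now (ii) follows from \eqref{eq:ideal}.
\end{proof}

We may and do assume that $\eta$ is so small that (ii) gives a positive lower bound
for the mass of $u(S)$.

\section{Construction of the Blow-up}\label{sec:beams}

We now prove Theorem \ref{thm:main}. Put $\varsigma=0$ in case (A) and
$\varsigma=3/(3-r)$ in case (B). Choose $\nu\ge\max(\nu_0,8\varsigma+17)$ in
Proposition \ref{prop:cycle}, large also in terms of $p_1,\alpha,\beta$. Set
\[
\tau_n=S^{-n},\qquad V_n=\tau_n^\nu,\qquad L_n=\tau_nV_n,\qquad
W_n=\tau_n^{-\varsigma},\qquad q=3+\frac1{2\nu}.
\]
Let $T=\tau_{n_0}$ and $\tau=T-t$. The integer $n_0$ is chosen last. In this section
$o(1)$ refers to $n_0\to\infty$, uniformly in $n\ge n_0$.

\emph{Stage $n$} is the time interval $\tau_{n+1}\le\tau\le\tau_n$. On it we use the
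variables
\[
s=\frac{\tau_n}\tau,\qquad y=\frac{sx}{L_n},\qquad w=\frac{x+\tau v}{L_n},\qquad
f=N\tau_n^{-1}V_n^{-3}F .
\]
By scaling and \eqref{eq:conf}, $F$ solves \eqref{eq:F} for $1\le s\le S$. The
passage from the end of one stage to the start of the next is exactly $\cR^m$. We
use the same letter for a function in both sets of variables. The weight
\[
\fp=\jb{v/V_n}^{-q}=\jb{sw-y}^{-q}
\]
is constant along trajectories, and $Q^+(\fp,\fp)\lesssim\fp$ in the stage
variables. Our choice of $q$ gives
\begin{equation}\label{eq:resc}
\cR^m\big(\fp|_{s=S}\big)\le S^{-1-3\nu+\nu q}\,\fp|_{s=1}
=S^{-1/2}\fp|_{s=1}\le\tfrac13\fp|_{s=1}.
\end{equation}

\subsection{The beams}

Let $Y$ and $\Delta$ be parameters, to be fixed in Section \ref{ssec:ind}
independently of $n_0$. Take the sets $\Sigma_i$ from Proposition \ref{prop:abs}.
Choose smooth, compactly supported functions $0\le\psi_i(s,y)\le1$ which vanish
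unless $(s,y_i)\in\Sigma_i^{2\zeta}$, and which equal one when
$(s,y_i)\in\Sigma_i^{3\zeta/2}$ and $|y|\le Y'+1$. Let $\phi\ge0$ be a smooth
function with integral one, supported in a small ball about the origin. For each
$i$ choose an index $j\ne i$, and let $e_j$ be the corresponding unit vector.
Define
\[
B^0_{n,i}(t,x,v)=\tau_n^{-2}W_n^{-3}\phi(v/W_n-e_j)\,\psi_i(s_\dagger,y_\dagger),
\qquad B^0=\sum_{n\ge n_0}\sum_{i=1}^3B^0_{n,i}.
\]
Here $(s_\dagger,y_\dagger)$ are the stage $n$ coordinates of the point at which the
trajectory through $(t,x,v)$ crosses the plane $x_j=0$. The value is zero if the
crossing does not occur in stage $n$. Each $B^0_{n,i}$ is a smooth solution of the
free transport equation, with speeds between $W_n/2$ and $2W_n$.

At $t=0$, the support of $B^0_{n,i}$ has measure $O(W_n^4\tau_nL_n^2)$ and lies in
$|x|+|v|\lesssim W_n$. An $x$-derivative costs a factor $L_n^{-1}$. Hence, for
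$1\le p\le p_1$,
\[
\|\jb x^\beta\jb v^\beta B^0_{n,i}(0)\|_{L^p}\lesssim\tau_n^{-c}L_n^{2/p},\qquad
\|B^0_{n,i}(0)\|_{H^{\alpha,\beta}}\lesssim\tau_n^{-c}L_n^{1-\alpha},
\]
where $c$ depends only on $\varsigma$ and $\beta$. These bounds are summable for
large $\nu$. In case (A) the supports are uniformly bounded. In case (B) the sum is
locally finite and $\jb v^rB^0_{n,i}\lesssim\tau_n$. Thus $B^0(0)$ has all the
properties required of $f_0$.

We need three facts about the beams.

\emph{Their pattern.} A particle of beam $k$ crosses its plane within $O(L_k)$ of
the origin. It does so at a time whose distance from the ends of stage $k$ is
$\gtrsim\tau_k$. So during stage $n\ne k$,
\begin{equation}\label{eq:far}
|x|\gtrsim\max(\tau_k,\tau_n)\quad\text{on the support of }B^0_{k,i}.
\end{equation}
In particular only beam $n$ is present in $|y|\le Y'$ during stage $n$. In that
region, $s_\dagger-s$ and the two components of $y_\dagger-y$ orthogonal to $e_j$
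are as small as we wish, if the support of $\phi$ is small and $n_0$ is large.
Therefore, for $|y|\le Y'$,
\begin{equation}\label{eq:pattern}
\begin{aligned}
\int B^0\,dv&\ge\tau_n^{-2}&&\text{if }(s,y_i)\in\Sigma_i^\zeta\text{ for some }i,\\
\int B^0\,dv&=0&&\text{if }(s,y_i)\notin\Sigma_i^{3\zeta}\text{ for all }i .
\end{aligned}
\end{equation}

\emph{Their mutual absorption.} Let $\varphi_k=\min(1,L_k/|x|)$. At a given
$(t,x)$, the velocities of beam $k$ satisfy
$|v\wedge x|/|x|\lesssim\varphi_kW_k$. They therefore lie in a set of the type
considered in Lemma \ref{lem:gain}(e). Put
\[
\Psi(t,x)=\sum_k\tau_k^{-2-\varsigma}\varphi_k^{1/4},
\]
summing over the beams present at $(t,x)$. Then $\int B^0dv\lesssim\Psi$. Along any
trajectory with $|v|\ge1/2$,
\begin{equation}\label{eq:BB}
\int_0^T\Psi\,dt\lesssim\sum_{k\ge n_0}\tau_k^{-2-\varsigma}L_k^{1/4}=o(1).
\end{equation}

\emph{The particles they scatter.} Suppose that $0\le G\le K_2\fp$ in the variables
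of stage $n$, where $K_2$ is a constant. In the original variables, Lemma
\ref{lem:gain}(e) gives
\[
Q^s(B^0,G)+Q^+(B^0,B^0)\lesssim(\tau_n^{-1}\Psi+\Psi^2)\,\Pi_{V_n}.
\]
In these variables the function $\fp$ becomes
$N\tau_n^{-1}V_n^{-3}\jb{v/V_n}^{-q}\approx\tau_n^{-1/2}(V_n+|v|)^{-q}$. The ratio
of the two expressions is
\begin{equation}\label{eq:ratio}
\lesssim\tau_n^{1/2}(\tau_n^{-1}\Psi+\Psi^2)\min(1,V_n+|v|).
\end{equation}
By \eqref{eq:far}, $\varphi_k\lesssim V_k$ for $k\ne n$, and so
$\Psi\le o(1)+\tau_n^{-2-\varsigma}\varphi_n^{1/4}$. Along any trajectory,
\[
\min(1,V_n+|v|)\int_{\text{stage }n}\varphi_n^{1/4}dt
\lesssim\min(1,V_n+|v|)\,\tau_n\min(1,V_n/|v|)^{1/4}\lesssim\tau_nV_n^{1/4}.
\]
Hence the integral of \eqref{eq:ratio} over the stage is
$o(1)+O(\tau_n^{-3-2\varsigma+\nu/4})=o(1)$. We have shown that
\begin{equation}\label{eq:source}
\begin{gathered}
\text{along any trajectory in stage $n$, the source }
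Q^s(B^0,G)+Q^+(B^0,B^0)\\
\text{contributes at most }o(1)\,\fp .
\end{gathered}
\end{equation}

\subsection{The induction}\label{ssec:ind}

Mollifying $g$ and cutting off in $y$, we find $G_0\in C_c^\infty(\Omega)$ with
$0\le G_0\le\|g\|_\infty$, such that $|G_0-g|\le\delta/2$ on $\Omega$ outside an
$\eta$-thin set. We regard $G_0$ as a function in the variables of stage $n_0$, and
set
\[
f_0=B^0(0)+G_0 .
\]
We seek $f=\chi B^0+G$, where along trajectories
\[
\dot\chi=-\rho_f\chi,\quad\chi(0)=1,\qquad
\dot G=Q^+(f,f)-\rho_fG,\quad G(0)=G_0 .
\]
On $[0,T']$ with $T'<T$, the function $\Psi$ is bounded. By Lemma
\ref{lem:gain}(b),(e), the right sides are therefore locally Lipschitz in
$\chi\in L^\infty$ and $G\in L^1\cap\{\|G\|_{(q)}<\infty\}$. There is a unique local
solution. It has $0\le\chi\le1$ and $G\ge0$, it conserves mass, and it continues as
long as $\|G\|_{(q)}$ is bounded.

We prove the following statement by induction on $n\ge n_0$, for a small constant
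$\kappa>0$.
\begin{itemize}
\item[$(\mathrm H_n)$] The solution exists up to the start of stage $n$. At that
time, in the variables of stage $n$, $G\one_\Omega$ is admissible and
$G\le\kappa\fp$ outside $\Omega$. Up to that time, $\int\rho_G\,dt\le n$ along every
trajectory with $|v|\ge1/2$.
\end{itemize}
The case $n=n_0$ holds with room to spare, which will justify Remark
\ref{rem:stable}. The constants are chosen in the order
$K_2,K_1,\kappa,Y,\Delta,\phi,n_0$. Below, $C$ may depend on the constants $D$ and
$K$ of Proposition \ref{prop:abs}, but on nothing in this list.

Assume $(\mathrm H_n)$, and work in the variables of stage $n$. Let $u$ solve
\[
(\partial_s+w\cdot\nabla_y)u+Ns\rho_Fu=Ns\,Q^+(u,u),\qquad u(1)=G(1)\one_\Omega .
\]
By monotone iteration, $0\le u\le G$. Put $\bar u=G-u$. Then $u$ solves the equation
of Proposition \ref{prop:abs} with
\[
a=Ns\,(\rho_{\chi B^0}+\rho_{\bar u}).
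\]
We make the bootstrap assumption
\begin{equation}\label{eq:boot}
G\le K_2\fp,\qquad \bar u\le K_1\kappa\fp\le\fp .
\end{equation}

\emph{The absorption has the required form.} By $(\mathrm H_n)$, \eqref{eq:BB} and
\eqref{eq:boot}, on the support of the beams
\[
\chi\ge e^{-n-1-CK_2}\ge e^{-1-CK_2}\tau_n^{1/2},
\]
because $S\ge e^2$. The beams contribute $\tau_ns^{-2}\int\chi B^0dv$ to $a$, where
the integral is in the original variables. By \eqref{eq:pattern}, this contribution
is $\gtrsim\tau_n^{-1/2}\ge H$ on the first set in \eqref{eq:a}, and it vanishes on
the second. The contribution of $\bar u$ is at most $CK_1\kappa\le a_0$. Thus
\eqref{eq:a} holds for as long as \eqref{eq:boot} does. Extending $a$ beyond that
time so as to satisfy \eqref{eq:a}, we may apply Proposition \ref{prop:abs}(i). It
gives
\begin{equation}\label{eq:u}
u\le K\jb z^{-10}\le C\jb y^{-2}\fp .
\end{equation}

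\emph{The remainder.} The gain term for $\bar u$ consists of
$Ns(Q^s(u,\bar u)+Q^+(\bar u,\bar u))$ and the terms bounded in
\eqref{eq:source}. Let $\mathsf r(s)=\sup\bar u/\fp$. Along a trajectory,
\begin{equation}\label{eq:ubar}
\frac{\bar u}\fp(s)\le\kappa+o(1)
+C\int_1^s\big(\jb{y(s')}^{-2}\mathsf r(s')+\mathsf r(s')^2\big)\,ds' .
\end{equation}
Since $\mathsf r\le1$, Gronwall's inequality gives $\mathsf r\le C\kappa$. Together
with \eqref{eq:u}, this improves \eqref{eq:boot} if $K_2$ and $K_1$ are large and
$\kappa$ is small. So the solution exists throughout stage $n$, and all conclusions
of Proposition \ref{prop:abs} apply.

\emph{The end of the stage.} We check $(\mathrm H_{n+1})$ in three regions.

On $\Omega_S$ we have $\bar u\le K_1\kappa\le\delta/2$. By Proposition
\ref{prop:abs}(ii), $\one_\Omega\cR^mG(S)$ is admissible.

Next let $|z(S)|\ge Y$. Along any trajectory,
\begin{equation}\label{eq:pass}
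\int_1^S\jb{y(s)}^{-2}ds\le C/|z(S)| ,
\end{equation}
since either $|w|\gtrsim|z(S)|$, or $|y(s)|\gtrsim|z(S)|$ throughout the stage. By
\eqref{eq:ubar},
\[
\bar u(S)\le\big(\kappa+o(1)+CK_1\kappa/Y+CK_1^2\kappa^2\big)\fp\le2\kappa\fp
\]
for $\kappa$ small and $Y$ large. Also $u\le K\jb z^{-10}\le\kappa\fp$ for $Y$
large.

Finally let $|z(S)|\le Y$ and $z(S)\notin\Omega_S$. The loss rate of $G$ is at
least $a$. By Proposition \ref{prop:abs}(iii) and \eqref{eq:source},
\[
G(S)\le\big(K_2e^{-1/\Delta}+CK_2^2\Delta+o(1)\big)\fp\le\kappa\fp
\]
for $\Delta$ small.

Thus $G(S)\le3\kappa\fp$ outside $\Omega_S$, and \eqref{eq:resc} gives the bound
required outside $\Omega$. A trajectory with $|v|\ge1/2$ has
$|z|\gtrsim V_n^{-1}$. By \eqref{eq:boot}, \eqref{eq:u} and \eqref{eq:pass}, the
integral of $\rho_G$ along it over stage $n$ is at most $CK_1\kappa+o(1)\le1$. This
proves $(\mathrm H_{n+1})$.

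\subsection{Conclusion}

The solution exists on $[0,T)$. On $[0,T']$ we have $f\le B^0+G$, where $G$ is
integrable, $\|G\|_{(q)}$ is bounded, and $\int B^0dv$ is bounded. This gives the
bounds in Theorem \ref{thm:main}(i). Uniqueness is Lemma \ref{lem:uniq}.

In each stage the mass of $u$ is non-increasing, and it is bounded below at $s=S$.
By \eqref{eq:u}, a fixed positive mass therefore lies in a fixed ball of the $z$
variable at all times. We have $dx\,dv=(L_nV_n)^3dy\,dw$. Hence, during stage $n$,
\[
\int_{|x|\le CL_n}\int_{|v|\le CV_n}f\,dv\,dx\gtrsim\tau_n^{-1}L_n^3 .
\]
H\"older's inequality gives
$\|f\|_{L^p}\gtrsim\tau_n^{-1}V_n^{-3}(L_nV_n)^{3/p}$. H\"older's inequality and
the Sobolev embedding in $x$ give
$\|f\|_{H^{\alpha',0}}\gtrsim\tau_n^{1/2}L_n^{-\alpha'}$. Since
$\tau_n\approx T-t$, these are the bounds \eqref{eq:blow}. \qed

\appendix

\section{Bilinear Estimates for the Gain Term}\label{app:gain}

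\begin{proof}[Proof of Lemma \ref{lem:gain}]
Write $v_*=v+a\omega+\xi$ with $\xi\perp\omega$, so that $v'=v+a\omega$ and
$v_*'=v+\xi$. For $f,g\ge0$,
\[
Q^+(f,g)(v)\le\|\mathbf b\|_\infty\int_{\mathbb S^2}\mathsf Xf\cdot\mathsf Yg\,d\omega,
\qquad\mathsf Xf=\int_\R f(v+a\omega)\,da,\quad
\mathsf Yg=\int_{\omega^\perp}g(v+\xi)\,d\xi .
\]
Polar coordinates give
\begin{equation}\label{eq:polar}
\int\mathsf Xf\,d\omega=2\int\frac{f(w)\,dw}{|v-w|^2},\qquad
\int\mathsf Yg\,d\omega=2\pi\int\frac{g(w)\,dw}{|v-w|}.
\end{equation}
Let $v^\perp=v-(v\cdot\omega)\omega$. We have
$\mathsf XP_k=c\jb{v^\perp}^{1-k}$ and $\mathsf YP_k=c'\jb{v\cdot\omega}^{2-k}$. By
\eqref{eq:polar}, their integrals over the sphere are $O(\jb v^{-2})$ and
$O(\jb v^{-1})$ respectively.

(a) Splitting the integrals at the optimal radius gives
\[
\mathsf Xf\lesssim\|f\|_\infty^{2/3}\Big(\int f(v+a\omega)a^2da\Big)^{1/3},\qquad
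\mathsf Yg\lesssim\|g\|_\infty^{1/3}\Big(\int g(v+\xi)|\xi|\,d\xi\Big)^{2/3}.
\]
Apply H\"older's inequality in $\omega$ and then \eqref{eq:polar}.

(b) One of $|v^\perp|$ and $|v\cdot\omega|$ is at least $|v|/2$. Hence
\[
\mathsf XP_k\cdot\mathsf YP_k\lesssim
\jb v^{2-k}\mathsf XP_k+\jb v^{1-k}\mathsf YP_k ,
\]
and we integrate in $\omega$.

(c) For $|v|\le2L+2$ use (a). Let $|v|$ be larger. If $\mathsf Xh\ne0$, then
$|v^\perp|\le L$, and so $\mathsf YP_k\lesssim|v|^{2-k}$. If $\mathsf Yh\ne0$, then
$|v\cdot\omega|\le L$, and so $\mathsf XP_k\lesssim|v|^{1-k}$. Now \eqref{eq:polar}
gives $Q^s(h,P_k)\lesssim\|h\|_1|v|^{-k}$.

(d) This follows from \eqref{eq:polar}, since $\mathsf XP_k$ and $\mathsf YP_k$ are
bounded.

(e) Let $p=V^{-3}P_q(\cdot/V)$. For $|v|\ge2W$, the argument for (c) gives
\[
Q^s(\one_E,p)\lesssim|E|\,V^{q-3}|v|^{-q}\lesssim W^3\varphi^2\,\Pi_V .
\]
For $|v|\le2W$ we use
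\[
\mathsf Y\one_E\lesssim\varphi W^2,\qquad
\mathsf X\one_E\lesssim W\min(1,\varphi/|\omega\wedge e|)
\le W\varphi^{1/2}|\omega\wedge e|^{-1/2}.
\]
By scaling, $\int\mathsf Xp\,d\omega\lesssim(V+|v|)^{-2}$. We also claim that
\[
\int|\omega\wedge e|^{-1/2}\,\mathsf Yp\,d\omega\lesssim(V+|v|)^{-1}.
\]
Indeed, where $|v\cdot\omega|\ge|v|/2$ we have
$\mathsf Yp\lesssim(V+|v|)^{-1}$ pointwise. The rest of the sphere is a union of
circles of radius at least $1/2$. On each of them $\mathsf Yp$ is constant and
$|\omega\wedge e|^{-1/2}$ has bounded mean, so the claim follows from the bound on
$\int\mathsf Yp\,d\omega$. Altogether, for $|v|\le2W$,
\[
Q^s(\one_E,p)\lesssim W^2\varphi^{1/2}(V+|v|)^{-2}\lesssim W^q\varphi^{1/2}\,\Pi_V,
\]
where we used $q\ge3$. For the second estimate we may assume
$\varphi\le\varphi'$. Bound $\one_{E'}\lesssim(W')^qP_q$, apply the first estimate
with $V=1$, and note that $\Pi_1\lesssim\Pi_V$.
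\end{proof}

\section{Uniqueness}\label{app:uniq}

The following is a simple instance of the weak--strong uniqueness principle of
Lions \cite{Li}.

\begin{lemma}\label{lem:uniq}
Let $f$ and $\tilde f$ be solutions on $[0,T']$ with the same datum. If $f$
conserves mass and $\rho_f$ is bounded, then $\tilde f=f$.
\end{lemma}

\begin{proof}
Let $h=\min(f,\tilde f)$ and $d=f-h$. Along almost every trajectory,
\[
\dot d\le Q^+(f,f)-Q^+(h,h)+f\,(\rho_{\tilde f}-\rho_f)_+ .
\]
The integral of the right side in $v$ is
\[
\rho_f^2-\rho_h^2+\rho_f(\rho_{\tilde f}-\rho_f)_+
\le\rho_f\,(2\rho_d+\rho_{\tilde f-h}).
\]
Since $\|\tilde f\|_{L^1}\le\|f\|_{L^1}$, we have
$\|\tilde f-h\|_{L^1}\le\|d\|_{L^1}$. Thus
$\|d(t)\|_{L^1}\le3\|\rho_f\|_\infty\int_0^t\|d\|_{L^1}$. It follows that $d=0$,
and then $\tilde f=h=f$.
\end{proof}

\end{document}
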